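\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\nf}{\mathbf n}
\newcommand{\wh}{\widehat}
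\newcommand{\enorm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jump}[1]{[\![\partial_\nf #1]\!]}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\refine}{\operatorname{refine}}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\Copt}{C_{\rm opt}}
\newcommand{\Clin}{C_{\rm lin}}
\newcommand{\qlin}{q_{\rm lin}}
\newcommand{\Ccls}{C_{\rm cls}}
\newcommand{\Ccon}{C_{\rm con}}
\newcommand{\Cmark}{C_{\rm mark}}
\newcommand{\Npre}{N_{\rm pre}}

\title{Instance optimality of the adaptive\\ SUPG finite element method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the adaptive SUPG method with D\"orfler marking is instance optimal for every bulk parameter $\theta<1$, in any dimension $d\ge2$ and for any polynomial degree. The constants grow at most polynomially with the global P\'eclet number, and they are independent of it after a preasymptotic phase. If the largest elements are refined as well, this phase ends after $\mathcal O(\eps^{-d})$ elements, and this order is sharp. The standard adaptive FEM for the Poisson problem is a special case.
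\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model problem}
When convection dominates diffusion, solutions of elliptic problems develop thin layers. Computations then usually combine a stabilized discretization, such as the streamline upwind Petrov--Galerkin method (SUPG) of~\cite{BH82}, with local mesh-refinement. The residual estimator of~\cite{Ver05,TV15} can drive the refinement, and its reliability constant does not depend on the diffusion parameter. We compare the meshes obtained in this way with the best possible ones.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with outer normal $\nf$, whose boundary is split into $\Gamma_D$ and $\Gamma_N$. With $Kv:=\al\cdot\nabla v+\beta v$, the problem reads
\begin{equation}\label{eq:strong}
 -\eps\Delta u+Ku=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma_D,\qquad \eps\,\partial_\nf u=g\ \text{ on }\Gamma_N.
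\end{equation}
Our assumptions are those of~\cite{TV15,EP19}, except that $\eps$ need not be small:
\begin{itemize}
\item $\eps>0$, $\al\in W^{1,\infty}(\Omega)^d$, $\beta\in L^\infty(\Omega)$, $f\in L^2(\Omega)$, and $g\in L^2(\Gamma_N)$;
\item $\beta-\frac12\nabla\cdot\al\ge\gamma$ and $\|\beta\|_{L^\infty(\Omega)}\le c_\beta\gamma$ for some $\gamma,c_\beta\ge0$;
\item $\Gamma_D$ has positive measure, and $\al\cdot\nf\ge0$ on $\Gamma_N$.
\end{itemize}
Let $V:=\{v\in H^1(\Omega):v|_{\Gamma_D}=0\}$. The weak solution $u\in V$ is characterized by
\[
 b(u,v):=\eps(\nabla u,\nabla v)+(Ku,v)=(f,v)+(g,v)_{\Gamma_N}\quad\text{for all }v\in V.
\]

\subsection{The SUPG discretization}
Given a conforming simplicial mesh $\TT_\bullet$ and $p\ge1$, let $\XX_\bullet:=\PP^p(\TT_\bullet)\cap V$. With parameters $\vartheta_T\ge0$, put
\[
 b_\bullet(w,v):=b(w,v)+\sum_{T\in\TT_\bullet}\vartheta_T\,(-\eps\Delta w+Kw,\al\cdot\nabla v)_T.
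\]
The SUPG solution $u_\bullet\in\XX_\bullet$ solves
\[
 b_\bullet(u_\bullet,v)=(f,v)+(g,v)_{\Gamma_N}+\sum_{T\in\TT_\bullet}\vartheta_T\,(f,\al\cdot\nabla v)_T\quad\text{for all }v\in\XX_\bullet.
\]
Since $\Delta u\in L^2(\Omega)$, this is equivalent to
\begin{equation}\label{eq:consistent}
 b_\bullet(u-u_\bullet,v)=0\quad\text{for all }v\in\XX_\bullet.
\end{equation}

\subsection{Contributions and outline}
Our starting point is the work of Erath and Praetorius~\cite{EP19}. Their algorithm uses D\"orfler marking~\cite{Dor96} with bulk parameter $\theta$ and also marks one largest element in every step. They prove linear convergence beyond some index $\ell_0$, and optimal algebraic rates if $\theta$ lies below a threshold which deteriorates with the local P\'eclet numbers.

More is known for Galerkin methods. Optimal rates for small $\theta$ are proved in~\cite{Ste07,CKNS08,CFPP14} and, for non-symmetric problems, in~\cite{FFP14,BHP17,Fei22}. The axioms of~\cite{CFPP14} alone cannot remove the restriction on $\theta$; see~\cite{DK21}. Diening and Storn~\cite{DS26} recently obtained optimal rates for all $\theta<1$ for the Poisson problem, and Li~\cite{Li26} obtained optimal rates for maximum marking. The stronger property of \emph{instance optimality} compares each computed mesh with every mesh that has a fixed fraction of its elements. Diening, Kreuzer, and Stevenson~\cite{DKS16} established it for a modified maximum strategy for the two-dimensional Poisson problem; see~\cite{KS16,IP21} for extensions. Other routes to near-best meshes use coarsening~\cite{BD04,BDD04}. We know of no instance optimality result for D\"orfler marking, even for the Poisson problem.

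To describe our results, let $N_\bullet:=\#\TT_\bullet-\#\TT_0$. Let $\eta_\ell$ be the estimator in step $\ell$, let $E_\star$ be the best energy error plus oscillation on an arbitrary admissible mesh $\TT_\star$, and let $\Lambda$ be the global P\'eclet number from~\eqref{eq:Lambda} below. Theorem~\ref{thm:instance} shows, for \emph{every} $0<\theta<1$ and without additional marking, that
\begin{align*}
 N_\ell\ge\Lambda^\nu N_\star\quad&\Longrightarrow\quad\enorm{u-u_\ell}\lesssim\eta_\ell\le\Lambda^\nu E_\star,\\
 N_\ell\ge\Copt N_\star+\Npre\quad&\Longrightarrow\quad\enorm{u-u_\ell}\lesssim\eta_\ell\le\Copt E_\star.
\end{align*}
Here, $\nu$ and $\Copt$ are independent of $\eps$, and $\Npre$ is independent of $\ell$ and $\TT_\star$. For a variant which also refines the largest elements, we show that $\Npre\lesssim\Lambda^d$, and this order is sharp. Theorem~\ref{thm:linear} gives linear convergence from the first step on, with a contraction factor independent of $\eps$. The rate optimality theorems of~\cite{EP19,DS26} follow (Corollary~\ref{cor:rates}).

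The main new step is the counting argument of Proposition~\ref{prop:count}. The classical proof bounds the marked elements of \emph{each} step by $N_\star$, and it needs an algebraic rate to sum these bounds. We charge step $\ell$ only for those bisections of $\TT_\star$ which the algorithm itself performs within the next few steps. Each bisection is then charged boundedly often.

Several ideas are borrowed. Common coarsenings of meshes, which are implicit in our argument, are central in~\cite{DKS16}. Subadditive local errors come from~\cite{BD04}, and the localization of best errors is due to Veeser~\cite{Vee16}. Estimator concentration was introduced in~\cite{DS26} and derived there from fractional Sobolev stability of the Ritz projection. We prove a version with local errors and mixed boundary conditions by an off-diagonal decay estimate, in the spirit of adaptive wavelet methods~\cite{CDD01}. Like~\cite{EP19}, we compare SUPG with an unstabilized method, but we use the Ritz projection of the Laplacian on an auxiliary mesh.

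Section~2 collects the properties of meshes and stabilization. Section~3 analyzes the estimator. Section~4 contains the algorithm and the main theorems, and Section~5 shows that a preasymptotic phase is unavoidable.

\medskip
{\bf General notation.}\quad
We write $(\cdot,\cdot)_\omega$ and $\|\cdot\|_\omega$ for the scalar product and norm of $L^2(\omega)$, and omit $\omega=\Omega$. Laplacians are taken elementwise. A constant is \emph{robust} if it depends only on $\Omega$, $\Gamma_D$, $\TT_0$, $p$, $c_\beta$, the constant $C_\vartheta$ from~\eqref{eq:S1}, and the marking parameters $\theta$ and $\Cmark$. The symbols $\lesssim$ and $\simeq$ hide robust constants only. Quantities that belong to a mesh carry its index. For elementwise quantities and sets $\UU$ of elements, we write $\eta_\bullet(\UU)^2:=\sum_{T\in\UU}\eta_\bullet(T)^2$, and so on. If $\gamma=0$, then $\gamma^{-1/2}:=\infty$.

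\section{Preliminaries}

\subsection{Energy norm}
The assumptions on the data give
\[
 \enorm{v}^2:=\eps\|\nabla v\|^2+\gamma\|v\|^2\le b(v,v)\quad\text{for all }v\in V.
\]
We measure the singular perturbation by
\begin{equation}\label{eq:Lambda}
 \Lambda:=2+\eps^{-1}\big(\|\al\|_{L^\infty(\Omega)}+\|\nabla\cdot\al\|_{L^\infty(\Omega)}\big)+(\gamma/\eps)^{1/2}.
\end{equation}

\subsection{Mesh-related quantities}
For a simplex $T$, let
\[
 h_T:=|T|^{1/d},\qquad\hslash_T:=\min\{\eps^{-1/2}h_T,\gamma^{-1/2}\},\qquad\Pe_T:=\|\al\|_{L^\infty(T)}h_T/(2\eps).
\]
For $\UU\subseteq\TT_\bullet$, the patch $\omega(\UU)$ consists of all elements of $\TT_\bullet$ that touch an element of $\UU$, and $\omega^2(\UU):=\omega(\omega(\UU))$. In norms and distances, sets of elements stand for their union. A function is \emph{supported in} $\UU$ if it vanishes on all other elements. For a positive continuous function $\varrho$, possibly a constant, put
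\[
 \TT_\bullet[\varrho]:=\{T\in\TT_\bullet:h_T<\min\nolimits_T\varrho\}.
\]
A \emph{size function} is a function $\varrho:\overline\Omega\to(0,1]$ with Lipschitz constant at most $1$.

\subsection{Mesh-refinement}
We use newest vertex bisection. The initial mesh $\TT_0$ resolves $\Gamma_D$ and satisfies the matching condition of~\cite{Ste08}. Let $\T$ be the set of conforming meshes generated from $\TT_0$. For $\TT_\bullet\in\T$, let $\II_\bullet$ be the set of simplices that are bisected on the way from $\TT_0$ to $\TT_\bullet$. Then
\[
 N_\bullet:=\#\TT_\bullet-\#\TT_0=\#\II_\bullet.
\]
We write $\TT_\bullet\le\TT_\circ$ if $\II_\bullet\subseteq\II_\circ$. The coarsest mesh above $\TT_\bullet$ in which all elements of $\MM\subseteq\TT_\bullet$ are bisected is denoted by $\refine(\TT_\bullet,\MM)$. We need the following facts from~\cite[Sections~4--6]{Ste08} and~\cite[Lemma~3.7]{CKNS08}.
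\begin{itemize}
\item[(M1)] The meshes are uniformly shape regular, and bisection halves the volume. In particular, only $\lesssim\tau^{-d}$ simplices with $h_T\ge\tau$ occur in all meshes together, for $0<\tau\le1$.
\item[(M2)] The overlay $\TT_\bullet\vee\TT_\circ$, whose set of bisected simplices is $\II_\bullet\cup\II_\circ$, belongs to $\T$.
\item[(M3)] If $\TT_{j+1}=\refine(\TT_j,\MM_j)$ for all $j<\ell$, then $N_\ell\le\Ccls\sum_{j<\ell}\#\MM_j$, with a robust constant $\Ccls\ge1$.
\item[(M4)] Each new element $T$ of $\refine(\TT_\bullet,\{A\})$ satisfies $h_A+\dist(T,A)\lesssim h_T$.
\end{itemize}

\begin{lemma}\label{lem:mesh}
Let $\TT_\bullet\in\T$ and let $\varrho$ be a size function. Let $\TT_\bullet^\varrho\le\TT_\bullet$ be the coarsest mesh in which all $A\in\II_\bullet$ with $h_A>\min_A\varrho$ are bisected. With a robust constant $0<c_0<1$, it holds that
\[
 h_T\ge c_0\max\nolimits_T\varrho\ \text{ for }T\in\TT_\bullet^\varrho,\qquad h_T\le\min\nolimits_T\varrho\ \text{ for }T\in\TT_\bullet^\varrho\setminus\TT_\bullet.
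\]
\end{lemma}

\begin{proof}
The set of these $A$ contains the ancestors of its members. Hence, $\TT_\bullet^\varrho$ arises from $\TT_0$ by successive calls $\refine(\cdot,\{A\})$ with such $A$. If $T$ is created by one of them, (M4) gives $\max_T\varrho\le\min_A\varrho+Ch_T\lesssim h_T$. For $T\in\TT_0$, use $\varrho\le1$. Finally, every $T\in\TT_\bullet^\varrho\setminus\TT_\bullet$ belongs to $\II_\bullet$ and is not bisected in $\TT_\bullet^\varrho$.
\end{proof}

Applied to $\varrho=1/\Lambda$ and a sufficiently fine mesh, the lemma provides $\TT_\Lambda\in\T$ with $c_0/\Lambda\le h_T\le1/\Lambda$ for all its elements. Our analysis uses the auxiliary meshes
\[
 \wh\TT_\bullet:=\TT_\bullet\vee\TT_\Lambda,
\]
and quantities on $\wh\TT_\bullet$ carry a hat. Note that
\begin{equation}\label{eq:same}
 \wh\TT_\bullet[H]=\TT_\bullet[H]\quad\text{for }0<H\le c_0/\Lambda.
\end{equation}

\subsection{Choice of the stabilization}
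We assume, for all $\TT_\bullet\in\T$, that
\begin{align}
 \vartheta_T\|\al\|_{L^\infty(T)}&\le C_\vartheta\,h_T\min\{1,\Pe_T\}&&\text{for all }T\in\TT_\bullet,\label{eq:S1}\\
 \tfrac12\enorm{v}^2&\le b_\bullet(v,v)&&\text{for all }v\in\XX_\bullet.\label{eq:S2}
\end{align}
In~\cite{EP19}, one has $\vartheta_T=\delta_0h_T$ if $\Pe_T>1$ and $\vartheta_T=\delta_1h_T^2/\eps$ otherwise, where $\delta_0,\delta_1$ are chosen such that~\eqref{eq:S2} holds. This satisfies~\eqref{eq:S1} with $C_\vartheta=\max\{\delta_0\|\al\|_{L^\infty(\Omega)},2\delta_1\}$. The Galerkin method, $\vartheta_T=0$, is also admissible.

\subsection{A contraction lemma}
We use the quasi-error argument of~\cite{CKNS08} in the following form.

\begin{lemma}\label{lem:contraction}
Let $0<q<1$, $C>0$, and $\xi\ge0$. Suppose that $a_i,e_i\ge0$ satisfy
\[
 e_{i+1}\le e_i\le C(a_i+\xi),\qquad a_{i+1}\le q\,a_i+C(e_i^2-e_{i+1}^2)^{1/2}\quad\text{for all }i\in\N_0.
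\]
Then $a_i+e_i\le\widetilde C\big(\widetilde q^{\,i}(a_0+e_0)+\xi\big)$, where $\widetilde C$ and $0<\widetilde q<1$ depend only on $q$ and $C$.
\end{lemma}

\begin{proof}
Young's inequality gives $a_{i+1}^2\le q_1a_i^2+C_1(e_i^2-e_{i+1}^2)$ with $q_1<1$. Thus, $\Phi_i:=a_i^2+C_1e_i^2$ satisfies $\Phi_{i+1}\le\Phi_i-(1-q_1)a_i^2$ and $\Phi_i\le C_2(a_i^2+\xi^2)$. Hence, $\Phi_{i+1}\le(1-(1-q_1)/C_2)\Phi_i+\xi^2$, and the geometric series yields the claim.
\end{proof}

\section{A posteriori error estimation}

\subsection{Residual estimator and total error}
For $v\in\XX_\bullet$, let $R(v):=f+\eps\Delta v-Kv$. Let $\jump{v}$ be the jump of the normal derivative on interior facets, $\partial_\nf v$ on Neumann facets, and zero on Dirichlet facets. Extend $g$ by zero to all facets outside $\Gamma_N$. The estimator of~\cite{Ver05,TV15,EP19} is
\[
 \eta_\bullet(T)^2:=\hslash_T^2\|R(u_\bullet)\|_T^2+\hslash_T\eps^{-1/2}\|g-\eps\jump{u_\bullet}\|_{\partial T}^2,\qquad\eta_\bullet:=\eta_\bullet(\TT_\bullet).
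\]
Since $\vartheta_T\|\al\|_{L^\infty(T)}\lesssim h_T$, it is robustly reliable~\cite{Ver05,TV15}:
\begin{equation}\label{eq:reliable}
 \enorm{u-u_\bullet}\lesssim\eta_\bullet.
\end{equation}
Our benchmark is the best total error
\[
 E_\bullet:=\inf_{v\in\XX_\bullet}\big(\enorm{u-v}+\osc_\bullet(v)\big),
\]
where, with the inner sum running over facets,
\[
 \osc_\bullet(v)^2:=\sum_{T\in\TT_\bullet}\Big(\hslash_T^2\min_{q\in\PP^{2p-1}}\|R(v)-q\|_T^2+\hslash_T\eps^{-1/2}\sum_{F\subset\partial T\cap\overline\Gamma_N}\min_{q\in\PP^{p-1}}\|g-q\|_F^2\Big).
\]
This oscillation is at most the one in~\cite{EP19}. Moreover, $\osc_\bullet(u_\bullet)\le\eta_\bullet$, so that
\begin{equation}\label{eq:Eeta}
 E_\bullet\lesssim\eta_\bullet.
\end{equation}

Dividing~\eqref{eq:strong} by $\eps$ replaces $\al,\beta,\gamma,f,g$ by their quotients with $\eps$, and $\vartheta_T$ by $\eps\vartheta_T$. This leaves $u$, $u_\bullet$, $\Lambda$, $c_\beta$, and $C_\vartheta$ unchanged, and multiplies $\enorm{\cdot}$, $\eta_\bullet(T)$, and $E_\bullet$ by $\eps^{-1/2}$. The algorithm and the main theorems are invariant under this scaling. \emph{Until the end of Section~4, we therefore assume that $\eps=1$.} Then
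\begin{equation}\label{eq:scaled}
\begin{aligned}
 &\min\{h_T,1/\Lambda\}\le\hslash_T\le h_T,&\qquad&\vartheta_T\|\al\|_{L^\infty(T)}\lesssim\Lambda h_T^2,\\
 &\|Kv\|\lesssim\Lambda\enorm{v},&&\|Kv\|_T\lesssim\Lambda^2\|v\|_{H^1(T)}.
\end{aligned}
\end{equation}

\subsection{An auxiliary Poisson problem}
With $\widetilde f:=f-Ku\in L^2(\Omega)$, the solution satisfies $(\nabla u,\nabla v)=(\widetilde f,v)+(g,v)_{\Gamma_N}$ for all $v\in V$. We equip $V$ and $\XX_\bullet$ with the scalar product $(\nabla\cdot,\nabla\cdot)$ and denote the orthogonal projection by $P_\bullet:V\to\XX_\bullet$. For $v\in\XX_\bullet$, define
\begin{align*}
 \zeta_\bullet(T,v)^2&:=h_T^2\|\widetilde f+\Delta v\|_T^2+h_T\|g-\jump{v}\|_{\partial T}^2,\\
 \rho_\bullet(T,v)^2&:=h_T^2\|\Delta v\|_T^2+h_T\|\jump{v}\|_{\partial T}^2,
\end{align*}
as well as $\zeta_\bullet(\UU):=\zeta_\bullet(\UU,P_\bullet u)$ and $\zeta_\bullet:=\zeta_\bullet(\TT_\bullet)$. Note that
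\begin{equation}\label{eq:residuals}
 \widetilde f+\Delta v=R(v)-K(u-v).
\end{equation}

We recall standard properties of this Poisson estimator~\cite{CKNS08,Ver13}. Reliability and stability state that, for $v,w\in\XX_\bullet$,
\begin{equation}\label{eq:stab}
 \|\nabla(u-P_\bullet u)\|\lesssim\zeta_\bullet,\qquad|\zeta_\bullet(\UU,v)-\zeta_\bullet(\UU,w)|\le\rho_\bullet(\UU,v-w)\lesssim\|\nabla(v-w)\|_{\omega(\UU)}.
\end{equation}
For $\TT_\bullet\le\TT_\circ$, $v\in\XX_\bullet$, and $T\in\TT_\bullet$, reduction reads
\begin{equation}\label{eq:red}
 \sum_{T'\in\TT_\circ,\,T'\subseteq T}\zeta_\circ(T',v)^2\le\zeta_\bullet(T,v)^2\cdot\begin{cases}1&\text{if }T\in\TT_\circ,\\2^{-1/d}&\text{otherwise},\end{cases}
\end{equation}
and the same holds for $\rho$. If $F$ is a facet of $T$ and $\omega_F$ is the union of the elements containing $F$, bubble functions give, for $v\in\XX_\bullet$,
\begin{equation}\label{eq:bubble}
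\begin{aligned}
 h_T\|\widetilde f+\Delta v\|_T&\lesssim\|\nabla(u-v)\|_T+h_T\min_{q\in\PP^{2p-1}}\|\widetilde f+\Delta v-q\|_T,\\
 h_T^{1/2}\|g-\jump{v}\|_F&\lesssim\|\nabla(u-v)\|_{\omega_F}+h_T\|\widetilde f+\Delta v\|_{\omega_F}+h_T^{1/2}\min_{q\in\PP^{p-1}}\|g-q\|_F.
\end{aligned}
\end{equation}

Let $Y_\bullet:=\bigoplus_{T\in\TT_\bullet}\big(L^2(T)\times L^2(\partial T)\big)$. Define $D_\bullet:\XX_\bullet\to Y_\bullet$ and $Z_\bullet:V\to Y_\bullet$ by
\[
 (D_\bullet v)_T:=\big(h_T\Delta v,\;h_T^{1/2}\jump{v}\big),\qquad(Z_\bullet w)_T:=\big(-h_T^{-1}w,\;\varsigma\,h_T^{-1/2}w\big),
\]
where $\varsigma=1/2$ on interior facets and $\varsigma=1$ on $\partial\Omega$. Then $\|(D_\bullet v)_T\|=\rho_\bullet(T,v)$ and $\|D_\bullet\|\lesssim1$. Elementwise integration by parts and the trace inequality show that
\begin{equation}\label{eq:ibp}
 (\nabla v,\nabla w)=\langle D_\bullet v,Z_\bullet w\rangle_{Y_\bullet},\qquad\|(Z_\bullet w)_T\|\lesssim h_T^{-1}\|w\|_T+\|\nabla w\|_T
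\end{equation}
for all $v\in\XX_\bullet$ and $w\in V$.

\subsection{Local errors}
For any simplex $T$ of any mesh, define
\[
 \mu(T)^2:=\min_{q\in\PP^p}\Big(\|\nabla(u-q)\|_T^2+h_T^2\|\widetilde f+\Delta q\|_T^2+h_T\|g-\partial_\nf q\|_{\partial T\cap\Gamma_N}^2\Big),
\]
and put $\mu_\bullet:=\mu(\TT_\bullet)$. The number $\mu(T)$ depends on $T$ alone, not on the surrounding mesh. Using the minimizer of $T$ on its descendants, we see that
\begin{equation}\label{eq:subadd}
 \mu(\UU)\le\mu_\bullet\quad\text{if $\UU$ is a subset of some mesh and }\UU\cap\II_\bullet=\emptyset.
\end{equation}
In particular, $\mu_\circ\le\mu_\bullet$ if $\TT_\bullet\le\TT_\circ$.

Let $\Pi_T$ be the $L^2(T)$-orthogonal projection onto $\PP^p$. For each Lagrange node $x\notin\overline\Gamma_D$ of $\TT_\bullet$, choose an element $T_x\ni x$. Define $J_\bullet:V\to\XX_\bullet$ by $(J_\bullet v)(x):=(\Pi_{T_x}v)(x)$ at these nodes. The next lemma is Veeser's localization~\cite{Vee16}; we include the proof to cover mixed boundary conditions.

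\begin{lemma}\label{lem:J}
For $v\in V$, let $\epsilon(T):=\min_{q\in\PP^p}\|\nabla(v-q)\|_T$. For every choice of the $T_x$,
\[
 h_T^{-1}\|v-J_\bullet v\|_T+\|\nabla(v-J_\bullet v)\|_T\lesssim\epsilon(\omega(T))\quad\text{for all }T\in\TT_\bullet.
\]
\end{lemma}

\begin{proof}
Poincar\'e, inverse, and trace inequalities give
\[
 h_T^{-1}\|v-\Pi_Tv\|_T+\|\nabla(v-\Pi_Tv)\|_T+h_T^{-1/2}\|v-\Pi_Tv\|_{\partial T}\lesssim\epsilon(T).
\]
Hence, $|\Pi_Tv-\Pi_{T'}v|\lesssim h_T^{1-d/2}(\epsilon(T)+\epsilon(T'))$ on a common facet of $T$ and $T'$, and $|\Pi_Tv|\lesssim h_T^{1-d/2}\epsilon(T)$ on a Dirichlet facet of $T$. Since $\Omega$ is Lipschitz, the elements containing a node are connected through facets containing that node. Each node in $\overline\Gamma_D$ lies on a Dirichlet facet. Thus, $|J_\bullet v-\Pi_Tv|\lesssim h_T^{1-d/2}\epsilon(\omega(T))$ at all nodes of $T$. Scaling finishes the proof.
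\end{proof}

\begin{lemma}\label{lem:mu}
For $\TT_\bullet\in\T$, $T\in\TT_\bullet$, and $W:=u-J_\bullet u$, it holds that
\begin{equation}\label{eq:W}
 h_T^{-1}\|W\|_T+\|\nabla W\|_T+h_T\|\Delta W\|_T\lesssim\mu(\omega(T)),\qquad\zeta_\bullet(T,J_\bullet u)\lesssim\mu(\omega^2(T)).
\end{equation}
Moreover,
\begin{equation}\label{eq:mu}
 \mu_\bullet\simeq\zeta_\bullet,\qquad\wh\mu_\bullet\lesssim E_\bullet\lesssim\eta_\bullet,\qquad\mu_\bullet\lesssim\Lambda E_\bullet.
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:J} bounds the first two terms in~\eqref{eq:W}. For the minimizer $q$ of $\mu(T)$, we thus have $\|\nabla(q-J_\bullet u)\|_T\lesssim\mu(\omega(T))$. Inverse estimates then bound $h_T\|\Delta W\|_T=h_T\|\widetilde f+\Delta J_\bullet u\|_T$ and the Neumann part of $\zeta_\bullet(T,J_\bullet u)$ by $\mu(\omega(T))$. The interior jumps are controlled by~\eqref{eq:bubble}. This proves~\eqref{eq:W}.

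Testing $\mu(T)$ with $P_\bullet u|_T$ gives $\mu_\bullet\lesssim\zeta_\bullet$ by~\eqref{eq:stab}. Conversely, $P_\bullet u-J_\bullet u=P_\bullet W$ gives $\zeta_\bullet\lesssim\zeta_\bullet(\TT_\bullet,J_\bullet u)+\|\nabla W\|\lesssim\mu_\bullet$.

Let $v\in\XX_\bullet$, and let $T$ be an element of a refinement of $\TT_\bullet$. By~\eqref{eq:residuals} and~\eqref{eq:bubble},
\begin{align*}
 \mu(T)\lesssim{}&\|\nabla(u-v)\|_T+h_T\|K(u-v)\|_T\\
 &+h_T\min_{q\in\PP^{2p-1}}\|R(v)-q\|_T+h_T^{1/2}\sum_{F\subset\partial T\cap\overline\Gamma_N}\min_{q\in\PP^{p-1}}\|g-q\|_F.
\end{align*}
If $T\in\wh\TT_\bullet$ lies in $T'\in\TT_\bullet$, then $h_T\le\min\{h_{T'},1/\Lambda\}\le\hslash_{T'}$. Summation and~\eqref{eq:scaled} give $\wh\mu_\bullet\lesssim E_\bullet$. For $T\in\TT_\bullet$, we use $h_T\lesssim1$ and $h_T\lesssim\Lambda\hslash_T$ instead, and obtain $\mu_\bullet\lesssim\Lambda E_\bullet$. Finally, recall~\eqref{eq:Eeta}.
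\end{proof}

\subsection{Concentration of the Poisson estimator}
The following lemma says that a discrete function which is nearly harmonic at scale $\varrho$ contributes little to the estimator on much smaller elements. It replaces elliptic regularity in all that follows.

\begin{lemma}\label{lem:decay}
There is a robust exponent $0<\kappa\le1/2$ with the following property. Let $\TT_\bullet\in\T$, let $\varrho$ be a size function, and let $z\in\XX_\bullet$ and $\xi\ge0$ satisfy
\[
 |(\nabla z,\nabla v)|\le\xi\,\big(\|\nabla v\|+\|v/\varrho\|\big)\quad\text{for all $v\in\XX_\bullet$ supported in }\TT_\bullet[\varrho].
\]
Then $\rho_\bullet(\TT_\bullet[t\varrho],z)\lesssim t^\kappa\|\nabla z\|+\xi$ for all $t>0$.
\end{lemma}

\begin{proof}
{\bf Step~1.} Put $\lambda:=c_0/2$, $\TT^i:=\TT_\bullet^{\lambda^i\varrho}$, and $\RR^i:=\TT^i\setminus\TT_\bullet$. Then $\TT^0\le\TT^1\le\dots\le\TT_\bullet$. By Lemma~\ref{lem:mesh}, each $T\in\RR^i$ satisfies
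\[
 \lambda^{i+1}\min\nolimits_T\varrho<h_T\le\min\nolimits_T\varrho.
\]
The lower bound shows that $T$ is bisected in $\TT^{i+1}$. Hence, $\RR^{i+1}$ consists of proper descendants of elements of $\RR^i$. The upper bound shows that $T$ is a union of elements of $\TT_\bullet[\varrho]$.

Let $z^i:=P^iz$, $a_i:=\rho^i(\RR^i,z^i)$, and $e_i:=\|\nabla(z-z^i)\|$, where superscripts refer to $\TT^i$. Stability, reduction, and the Pythagoras identity give
\[
 a_{i+1}\le2^{-1/(2d)}a_i+C(e_i^2-e_{i+1}^2)^{1/2}.
\]

{\bf Step~2.} In the definition of $J^i$, choose $T_x\in\TT^i\cap\TT_\bullet$ whenever possible. Then $w:=(1-J^i)(z-z^i)\in\XX_\bullet$ vanishes on $\TT^i\cap\TT_\bullet$. Thus, it is supported in $\RR^i$ and hence in $\TT_\bullet[\varrho]$. Lemma~\ref{lem:J} and~\eqref{eq:ibp} give $\|\nabla w\|+\|w/\varrho\|+\|Z^iw\|\lesssim e_i$. By orthogonality, the hypothesis, and~\eqref{eq:ibp} on $\TT^i$,
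\[
 e_i^2=(\nabla z,\nabla w)-(\nabla z^i,\nabla w)\lesssim(\xi+a_i)\,e_i.
\]
Since $a_0+e_0\lesssim\|\nabla z\|$, Lemma~\ref{lem:contraction} yields $a_i+e_i\lesssim\lambda^{\kappa i}\|\nabla z\|+\xi$ for some robust $0<\kappa\le1/2$.

{\bf Step~3.} For $t>c_0$, the claim follows from~\eqref{eq:stab}. Otherwise, take the largest $i$ with $t\le c_0\lambda^i$. By Lemma~\ref{lem:mesh}, no element of $\TT_\bullet[t\varrho]$ belongs to $\TT^i$, so all of them lie in elements of $\RR^i$. By~\eqref{eq:stab} and~\eqref{eq:red}, we get $\rho_\bullet(\TT_\bullet[t\varrho],z)\le a_i+Ce_i$. It remains to note that $\lambda^i\lesssim t$.
\end{proof}

\begin{proposition}[Concentration]\label{prop:concentration}
There is a robust constant $\Ccon$ with the following property. For all $\delta>0$, $\TT_\bullet\in\T$, and $\UU\subseteq\TT_\bullet$, there exists $\UU'\subseteq\TT_\bullet$ with
\[
 \#\UU'\le C_\delta\,\#\UU\qquad\text{and}\qquad\zeta_\bullet(\TT_\bullet\setminus\UU')\le\delta\mu_\bullet+\Ccon\,\mu(\TT_\bullet\setminus\UU),
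\]
where $C_\delta$ depends only on $\delta$ and on robust constants.
\end{proposition}

\begin{proof}
The operator $M:=D_\bullet D_\bullet^*$ on $Y_\bullet$ is self-adjoint with $\|M\|\lesssim1$. For $\cA\subseteq\TT_\bullet$, let $\chi_\cA$ be the orthogonal projection onto the components $T\in\cA$. For $k\in\mathbb Z$, let $\cA_k:=\{T\in\cA:2^{-k}\le h_T<2^{1-k}\}$.

{\bf Step~1.} Let $\cA=\cA_k\ne\emptyset$, $\FF\subseteq\TT_\bullet$, and $t>0$. We claim that
\begin{equation}\label{eq:block}
 h_T\le t\big(2^{-k}+\dist(T,\cA)\big)\ \text{ for all }T\in\FF\quad\Longrightarrow\quad\|\chi_\FF M\chi_\cA\|\lesssim t^\kappa.
\end{equation}
For a small robust $c>0$, the function $\varrho:=c\,(2^{-k}+\dist(\cdot,\cA))$ is a size function and $\omega(\cA)\cap\TT_\bullet[\varrho]=\emptyset$. Given $y\in Y_\bullet$, put $z:=D_\bullet^*\chi_\cA y$. If $v\in\XX_\bullet$ is supported in $\TT_\bullet[\varrho]$, then $(\nabla z,\nabla v)=\langle y,\chi_\cA D_\bullet v\rangle=0$. Since $\FF\subseteq\TT_\bullet[2t\varrho/c]$, Lemma~\ref{lem:decay} with $\xi=0$ gives $\|\chi_\FF D_\bullet z\|\lesssim t^\kappa\|y\|$. This is~\eqref{eq:block}.

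{\bf Step~2.} Let $\cS:=\omega^2(\UU)$ and $m\in\N$. Let $\UU'\supseteq\cS$ consist of all $T\in(\TT_\bullet)_j$, $j\in\mathbb Z$, for which there is a $k$ with $|j-k|\le m$ and $\dist(T,\cS_k)\le4^m2^{-k}$. Comparing volumes, we find $\#\UU'\lesssim8^{md}\#\UU$. Put $\FF:=\TT_\bullet\setminus\UU'$.

For $j\ge k$, \eqref{eq:block} gives $\|\chi_{\FF_j}M\chi_{\cS_k}\|\lesssim2^{-\kappa|j-k|}$. For $j<k$, the same bound follows from~\eqref{eq:block} with $\cA=\FF_j$, because $M$ is self-adjoint. If $|j-k|\le m$, every $T\in\FF_j$ satisfies $h_T\le2^{1-m}\dist(T,\cS_k)$, so the norm is even $\lesssim2^{-\kappa m}$. Young's convolution inequality on $\ell^2(\mathbb Z)$ yields
\[
 \|\chi_\FF M\chi_\cS\|\lesssim\sum_{n\in\mathbb Z}2^{-\kappa\max\{|n|,m\}}\lesssim m\,2^{-\kappa m}.
\]

{\bf Step~3.} Let $W:=u-J_\bullet u$ and $y:=Z_\bullet W$. By~\eqref{eq:ibp}, it holds that $P_\bullet u=J_\bullet u+D_\bullet^*y$. By~\eqref{eq:W}, we have $\|y_T\|\lesssim\mu(\omega(T))$. If $T\notin\cS$, then $\omega^2(T)\cap\UU=\emptyset$. Therefore,
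\[
 \zeta_\bullet(\FF)\le\zeta_\bullet(\FF,J_\bullet u)+\|M\chi_{\TT_\bullet\setminus\cS}\,y\|+\|\chi_\FF M\chi_\cS\,y\|\lesssim\mu(\TT_\bullet\setminus\UU)+m\,2^{-\kappa m}\mu_\bullet.
\]
The claim follows for sufficiently large $m$.
\end{proof}

\subsection{Comparison with the SUPG estimator}
On elements that are small relative to $1/\Lambda$, the SUPG estimator nearly coincides with the Poisson estimator on $\wh\TT_\bullet$. This holds no matter how coarse the rest of the mesh is.

\begin{lemma}\label{lem:fine}
For $0<t\le c_0^2$ and $\UU\subseteq\TT_\bullet[t/\Lambda]=\wh\TT_\bullet[t/\Lambda]$, it holds that
\[
 |\eta_\bullet(\UU)-\wh\zeta_\bullet(\UU)|\lesssim t^{\kappa/2}\eta_\bullet.
\]
\end{lemma}

\begin{proof}
Let $e:=u-u_\bullet$ and $z:=\wh P_\bullet e=\wh P_\bullet u-u_\bullet$. By~\eqref{eq:reliable} and~\eqref{eq:scaled}, we have $\|\nabla z\|\lesssim\eta_\bullet$ and $\|Ke\|\lesssim\Lambda\eta_\bullet$. Since $\hslash_T=h_T$ on $\UU$, \eqref{eq:residuals} and~\eqref{eq:stab} give
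\[
 |\eta_\bullet(\UU)-\wh\zeta_\bullet(\UU)|\le(t/\Lambda)\|Ke\|+\wh\rho_\bullet(\UU,z)\lesssim t\,\eta_\bullet+\wh\rho_\bullet(\UU,z).
\]
Put $s:=t^{1/2}$ and $\varrho:=s/\Lambda$. Any $v\in\wh\XX_\bullet$ supported in $\wh\TT_\bullet[\varrho]$ belongs to $\XX_\bullet$ by~\eqref{eq:same}. Hence, \eqref{eq:consistent} shows that
\[
 (\nabla z,\nabla v)=(\nabla e,\nabla v)=-(Ke,v)-\sum_{T\in\TT_\bullet[\varrho]}\vartheta_T\,(R(u_\bullet),\al\cdot\nabla v)_T.
\]
On these elements, $\vartheta_T\|\al\|_{L^\infty(T)}\lesssim s\,\hslash_T$. Thus, $|(\nabla z,\nabla v)|\lesssim s\,\eta_\bullet(\|v/\varrho\|+\|\nabla v\|)$. Lemma~\ref{lem:decay} on $\wh\TT_\bullet$ gives $\wh\rho_\bullet(\wh\TT_\bullet[s\varrho],z)\lesssim s^\kappa\eta_\bullet$, and $s\varrho=t/\Lambda$.
\end{proof}

On the remaining elements we lose powers of $\Lambda$. However, local errors on very small elements have little influence there.

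\begin{lemma}\label{lem:coarse}
Let $\TT_\bullet\le\TT_\circ$. Then
\begin{equation}\label{eq:monotone}
 \eta_\circ\lesssim\Lambda^5\mu_\circ\lesssim\Lambda^6E_\bullet\lesssim\Lambda^6\eta_\bullet.
\end{equation}
Moreover, there is a robust $0<c_1\le1$ such that, for $0<\tau\le H\le1$,
\begin{equation}\label{eq:coarse}
 \eta_\bullet(\TT_\bullet\setminus\TT_\bullet[H])\lesssim\Lambda^5H^{-1}\big(\tau^{\kappa/2}\mu_\bullet+\mu(\TT_\bullet\setminus\TT_\bullet[c_1\tau])\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose $c_1$ such that $h_{T'}\ge c_1h_T$ for all $T'\in\omega^2(T)$. Let $h_\bullet|_T:=h_T$, and abbreviate the bracket in~\eqref{eq:coarse} by $B$.

{\bf Step~1.} Let $y\in\XX_\bullet$, and let $v\in V$ have elementwise Laplacian in $L^2$. Integration by parts gives
\[
 (Kv,y)=\big(v,(\beta-\nabla\cdot\al)y-\al\cdot\nabla y\big)+(\al\cdot\nf\,v,y)_{\Gamma_N}.
\]
Together with~\eqref{eq:scaled} and the Friedrichs and trace inequalities, this shows that
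\begin{equation}\label{eq:lower}
\begin{aligned}
 &|b_\bullet(v,y)-(\nabla v,\nabla y)|\lesssim\Lambda^3Q(v)\|\nabla y\|,\\
 &\text{where }Q(v):=\|v\|+\|v\|_{\Gamma_N}+\|h_\bullet\nabla v\|+\|h_\bullet^2\Delta v\|.
\end{aligned}
\end{equation}
Split $u-u_\bullet=W+z$ with $W:=u-J_\bullet u$ and $z\in\XX_\bullet$. By~\eqref{eq:W} and the trace inequality on elements, $Q(W)^2\lesssim\sum_Th_T\,\mu(\omega(T))^2$. Hence, $Q(W)\lesssim\mu_\bullet$ and $Q(W)\lesssim B$. Furthermore, \eqref{eq:residuals}, \eqref{eq:stab}, and~\eqref{eq:W} give
\begin{equation}\label{eq:local}
\begin{aligned}
 \eta_\bullet(T)&\le\zeta_\bullet(T,J_\bullet u)+\rho_\bullet(T,z)+h_T\|K(W+z)\|_T\\
 &\lesssim\Lambda^2\big(\mu(\omega^2(T))+\|z\|_{H^1(\omega(T))}\big).
\end{aligned}
\end{equation}

{\bf Step~2.} By~\eqref{eq:S2}, \eqref{eq:consistent}, and~\eqref{eq:lower},
\[
 \tfrac12\|\nabla z\|^2\le b_\bullet(z,z)=-b_\bullet(W,z)\lesssim\Lambda^3\mu_\bullet\|\nabla z\|.
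\]
With~\eqref{eq:local}, we obtain $\eta_\bullet\lesssim\Lambda^5\mu_\bullet$ on every mesh. Now~\eqref{eq:monotone} follows from $\mu_\circ\le\mu_\bullet$ and~\eqref{eq:mu}.

{\bf Step~3.} Let $y\in\XX_\bullet$ solve $b_\bullet(v,y)=(z,v)$ for all $v\in\XX_\bullet$. By~\eqref{eq:S2}, it exists and satisfies $\|\nabla y\|\lesssim\|z\|$. Put $s:=\tau^{1/2}$. For $v\in\XX_\bullet$ supported in $\TT_\bullet[s]$, inverse estimates and $\|v\|_{\Gamma_N}^2\lesssim\|v\|\|\nabla v\|$ give $Q(v)\lesssim s^{1/2}(\|\nabla v\|+\|v\|/s)$. By~\eqref{eq:lower}, $|(\nabla y,\nabla v)|\lesssim\Lambda^3Q(v)\|z\|$. Lemma~\ref{lem:decay} with $\varrho=t=s$ and $\kappa\le1/2$ yields
\[
 \rho_\bullet(\TT_\bullet[\tau],y)\lesssim\Lambda^3\tau^{\kappa/2}\|z\|.
\]
Using~\eqref{eq:consistent}, \eqref{eq:ibp}, \eqref{eq:W}, and~\eqref{eq:lower}, and splitting the sum at $h_T=\tau$, we arrive at
\[
 \|z\|^2=-b_\bullet(W,y)\lesssim\sum_{T\in\TT_\bullet}\mu(\omega(T))\,\rho_\bullet(T,y)+\Lambda^3Q(W)\|z\|\lesssim\Lambda^3B\,\|z\|.
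\]
If $h_T\ge H$, an inverse estimate gives $\|z\|_{H^1(\omega(T))}\lesssim H^{-1}\|z\|_{\omega(T)}$. Summing~\eqref{eq:local} over these elements proves~\eqref{eq:coarse}.
\end{proof}

\section{Adaptive mesh-refinement}

\subsection{Adaptive algorithm}
We analyze the usual loop, supplemented by an optional last step.

\begin{algorithm}\label{alg}
{\sc Input:} Mesh $\TT_0$ and parameters $0<\theta\le1$ and $\Cmark\ge1$.\\
{\sc Loop:} For $\ell=0,1,2,\dots$, do the following.
\begin{itemize}
\item[\rm(i)] Compute $u_\ell$ and the indicators $\eta_\ell(T)$, $T\in\TT_\ell$.
\item[\rm(ii)] Among the sets $\UU\subseteq\TT_\ell$ with $\theta\eta_\ell^2\le\eta_\ell(\UU)^2$, choose one, $\MM_\ell$, whose cardinality is at most $\Cmark$ times the minimum.
\item[\rm(iii)] Compute $\TT:=\refine(\TT_\ell,\MM_\ell)$.
\item[\rm(iv)] Choose an integer $0\le n_\ell\le\#\MM_\ell$. Repeat $n_\ell$ times: replace $\TT$ by $\refine(\TT,\{T\})$, where $T$ is a largest element of $\TT$. Call the result $\TT_{\ell+1}$.
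\end{itemize}
{\sc Output:} Meshes $\TT_\ell$, solutions $u_\ell$, and estimators $\eta_\ell$.
\end{algorithm}

The \emph{standard} algorithm has $n_\ell=0$. It includes the algorithm of~\cite{EP19}, whose additional marking only doubles $\Cmark$. We call the choice $n_\ell=\#\MM_\ell$ \emph{balanced}; it is modeled on the expanded marking of~\cite{BHP17}. In all cases, (M3) gives
\begin{equation}\label{eq:closure}
 \sum_{j<\ell}\#\MM_j\le N_\ell\le2\Ccls\sum_{j<\ell}\#\MM_j,\qquad\text{and hence}\qquad\#\TT_{\ell+1}\lesssim\#\TT_\ell.
\end{equation}

Put $\delta:=\min\{\sqrt\theta/2,\sqrt{1-\theta}/5\}$ if $\theta<1$, and $\delta:=1/2$ if $\theta=1$. By Lemma~\ref{lem:fine}, we can fix a robust $0<t\le c_0^2$ such that $H:=t/\Lambda$ satisfies
\begin{equation}\label{eq:delta}
 |\eta_\ell(\UU)-\wh\zeta_\ell(\UU)|\le\delta\eta_\ell\quad\text{for all }\UU\subseteq\TT_\ell[H]\text{ and all }\ell.
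\end{equation}
Simplices with $h_T\ge H$ are called \emph{coarse}, and $\CC_\ell:=\TT_\ell\setminus\TT_\ell[H]$. By (M1), there are $\lesssim\Lambda^d$ coarse simplices in all meshes together. Define
\[
 \BB:=\{\ell\in\N_0:\MM_\ell\cap\CC_\ell\ne\emptyset\},\qquad n(\ell,\ell'):=\#\{j\notin\BB:\ell\le j<\ell'\}.
\]

\subsection{Linear convergence}
Apart from the steps in $\BB$, the estimator converges linearly with robust constants.

\begin{theorem}\label{thm:linear}
Let $0<\theta\le1$. Then $\#\BB\lesssim\Lambda^d$, and there are robust constants $\Clin\ge1$ and $0<\qlin<1$ such that, for all $\ell,k\in\N_0$,
\begin{align}
 \eta_{\ell+k}&\le\Clin\,\qlin^{\,n(\ell,\ell+k)}\,\eta_\ell\qquad\text{if }\ell+k\notin\BB,\label{eq:linear1}\\
 \eta_{\ell+k}&\le\Clin\,\Lambda^6\,\qlin^{\,k-\#\BB}\,\eta_\ell\qquad\text{in any case.}\label{eq:linear2}
\end{align}
\end{theorem}

\begin{proof}
Each step in $\BB$ bisects a coarse simplex, and no simplex is bisected twice. Hence, $\#\BB\lesssim\Lambda^d$. For $\ell\notin\BB$, the marking and~\eqref{eq:delta} give $\wh\zeta_\ell(\MM_\ell)\ge\frac12\sqrt\theta\,\eta_\ell$. Since $\wh\zeta_\ell\simeq\wh\mu_\ell\lesssim\eta_\ell$ by~\eqref{eq:mu}, we conclude that
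\begin{equation}\label{eq:good}
 \wh\zeta_\ell(\MM_\ell)\simeq\wh\zeta_\ell\simeq\wh\mu_\ell\simeq\eta_\ell\quad\text{for }\ell\notin\BB.
\end{equation}
Fix any $\ell$, and let $j_0<j_1<\dots$ be the indices $j\ge\ell$ outside $\BB$. Put $a_i:=\wh\zeta_{j_i}$ and $e_i:=\|\nabla(u-\wh P_{j_i}u)\|$. The meshes $\wh\TT_{j_i}$ are nested, and $\MM_{j_i}\subseteq\wh\TT_{j_i}\setminus\wh\TT_{j_{i+1}}$. By~\eqref{eq:stab}, \eqref{eq:red}, and~\eqref{eq:good}, Lemma~\ref{lem:contraction} applies with $\xi=0$ and robust constants. Thus, $\wh\mu_{j_i}\lesssim\qlin^i\wh\mu_{j_0}$. Since $\wh\mu_j$ is non-increasing in $j$, it follows that
\begin{equation}\label{eq:mulinear}
 \wh\mu_{\ell+k}\lesssim\qlin^{\,n(\ell,\ell+k)}\,\wh\mu_\ell\lesssim\qlin^{\,n(\ell,\ell+k)}\,\eta_\ell\quad\text{for all }\ell,k\in\N_0.
\end{equation}
Together with~\eqref{eq:good}, this proves~\eqref{eq:linear1}.

If $k<\#\BB$, then~\eqref{eq:linear2} follows from~\eqref{eq:monotone}. Otherwise, let $j$ be the last index in $[\ell,\ell+k]$ outside $\BB$. Then $n(\ell,j)\ge k-\#\BB$ and $\eta_{\ell+k}\lesssim\Lambda^6\eta_j$, and we apply~\eqref{eq:linear1} to $\eta_j$.
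\end{proof}

\subsection{Instance optimality}
This is our main result.

\begin{theorem}\label{thm:instance}
Let $0<\theta<1$. There are robust constants $\nu,\Copt\ge1$ such that the output of Algorithm~\ref{alg} has the following properties.
\begin{itemize}
\item[\rm(i)] For all $\ell\in\N_0$ and all $\TT_\star\in\T$,
\[
 N_\ell\ge\Lambda^\nu N_\star\quad\Longrightarrow\quad\eta_\ell\le\Lambda^\nu E_\star.
\]
\item[\rm(ii)] There exists $\Npre\ge1$ such that, for all $\ell\in\N_0$ and all $\TT_\star\in\T$,
\[
 N_\ell\ge\Copt N_\star+\Npre\quad\Longrightarrow\quad\eta_\ell\le\Copt E_\star.
\]
\item[\rm(iii)] For the balanced algorithm, {\rm(ii)} holds with $\Npre\lesssim\Lambda^d$.
\end{itemize}
\end{theorem}

By~\eqref{eq:reliable} and~\eqref{eq:Eeta}, one may replace $\eta_\ell$ by $\enorm{u-u_\ell}$, and $E_\star$ by $\eta_\star$, at the cost of robust factors. For the Poisson problem, $\Lambda=2$, and~(i) is instance optimality of the standard adaptive FEM.

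The proof rests on two auxiliary results. The first shows that coarse elements matter in boundedly many steps only.

\begin{lemma}\label{lem:exceptional}
The set $\BB':=\BB\cup\{\ell\in\N_0:\eta_\ell(\CC_\ell)>\delta\eta_\ell\}$ satisfies $\#\BB'\lesssim\Lambda^{d+14d/\kappa}$.
\end{lemma}

\begin{proof}
Let $\tau:=c\Lambda^{-14/\kappa}$ with a robust $0<c\le t$ to be fixed. Then $\tau\le H$. By~\eqref{eq:mu} and~\eqref{eq:linear2}, there is $k\lesssim\Lambda^d$ with $\mu_{\ell+k}\le\tau\eta_\ell$ for all $\ell$.

Suppose that no simplex with $h_T\ge c_1\tau$ is bisected in the steps $\ell,\dots,\ell+k-1$. Then $\TT_\ell\setminus\TT_\ell[c_1\tau]\subseteq\TT_{\ell+k}$, and so $\mu(\TT_\ell\setminus\TT_\ell[c_1\tau])\le\tau\eta_\ell$. With $\mu_\ell\lesssim\Lambda\eta_\ell$, \eqref{eq:coarse} gives
\[
 \eta_\ell(\CC_\ell)\lesssim\Lambda^7\tau^{\kappa/2}\eta_\ell=c^{\kappa/2}\eta_\ell,
\]
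where the hidden constant is independent of $c$. For small $c$, we obtain $\eta_\ell(\CC_\ell)\le\delta\eta_\ell$. By (M1), the supposition fails for $\lesssim k\tau^{-d}$ indices $\ell$ only.
\end{proof}

The second result counts the marked elements until the accuracy of $\TT_\star$ is reached.

\begin{proposition}\label{prop:count}
Let $0<\theta<1$. There is a robust constant $C_\star$ such that, for every $\TT_\star\in\T$, the set $\LL:=\{\ell\in\N_0:\eta_\ell>C_\star E_\star\}$ satisfies
\begin{equation}\label{eq:count}
 \#\MM_\ell\lesssim N_\star+\Lambda^d\quad\text{for all }\ell\in\LL,\qquad\text{and}\qquad\sum_{\ell\in\LL\setminus\BB'}\#\MM_\ell\lesssim N_\star.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step~1.} Recall that $\wh\mu_\ell\lesssim\eta_\ell$. We apply Proposition~\ref{prop:concentration} on $\wh\TT_\ell$, with a small robust multiple of $\delta$, and use~\eqref{eq:delta}. For each $\UU\subseteq\wh\TT_\ell$, this provides $\UU'\subseteq\wh\TT_\ell$ with
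\begin{equation}\label{eq:key}
 \#\UU'\lesssim\#\UU,\qquad\eta_\ell\big(\TT_\ell\setminus(\UU'\cup\CC_\ell)\big)\le2\delta\eta_\ell+\Ccon\,\mu(\wh\TT_\ell\setminus\UU).
\end{equation}
Since $\wh\TT_\ell\cap\II_\Lambda=\emptyset$, the set $\wh\TT_\ell\setminus\II_\star$ is disjoint from $\wh\II_\star=\II_\star\cup\II_\Lambda$. By~\eqref{eq:subadd} and~\eqref{eq:mu}, $\mu(\wh\TT_\ell\setminus\II_\star)\le\wh\mu_\star\lesssim E_\star$. Thus, we can fix $C_\star$ such that
\begin{equation}\label{eq:star}
 \Ccon\,\mu(\wh\TT_\ell\setminus\II_\star)\le\delta\eta_\ell\quad\text{for all }\ell\in\LL.
\end{equation}

{\bf Step~2.} For $\ell\in\LL$, take $\UU:=\wh\TT_\ell\cap\II_\star$. The right-hand side of~\eqref{eq:key} is at most $3\delta\eta_\ell\le\sqrt{1-\theta}\,\eta_\ell$. Hence, $(\UU'\cap\TT_\ell)\cup\CC_\ell$ satisfies the marking criterion. Quasi-minimality of $\MM_\ell$ gives the first bound in~\eqref{eq:count}.

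{\bf Step~3.} For $n\in\N$, let $\ell^+$ be the smallest index with $n(\ell,\ell^+)=n$. By~\eqref{eq:mulinear}, we can fix a robust $n$ such that $\Ccon\,\wh\mu_{\ell^+}\le\delta\eta_\ell$ for all $\ell$. For $\ell\in\LL\setminus\BB'$, we now take
\[
 \UU_\ell:=\wh\TT_\ell\cap\II_\star\cap\wh\II_{\ell^+}.
\]
These are the elements that are bisected in $\TT_\star$ and also in $\wh\TT_{\ell^+}$. Every other element of $\wh\TT_\ell$ lies in $\wh\TT_\ell\setminus\II_\star$ or in $\wh\TT_{\ell^+}$. With~\eqref{eq:star}, this shows that
\[
 \Ccon\,\mu(\wh\TT_\ell\setminus\UU_\ell)\le\Ccon\big(\mu(\wh\TT_\ell\setminus\II_\star)+\wh\mu_{\ell^+}\big)\le2\delta\eta_\ell.
\]
Since $\eta_\ell(\CC_\ell)\le\delta\eta_\ell$, \eqref{eq:key} yields $\eta_\ell(\TT_\ell\setminus\UU_\ell')\le5\delta\eta_\ell\le\sqrt{1-\theta}\,\eta_\ell$. Therefore, $\UU_\ell'\cap\TT_\ell$ satisfies the marking criterion, and $\#\MM_\ell\lesssim\#\UU_\ell$.

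{\bf Step~4.} Suppose that $T\in\II_\star$ belongs to some $\UU_\ell$. There is a unique index $i$ with $T\in\wh\TT_i\setminus\wh\TT_{i+1}$, and $T\in\UU_\ell$ forces $\ell\le i<\ell^+$. Thus, $\ell$ is one of the last $n$ indices in $[0,i]$ outside $\BB$. Consequently, $T$ belongs to at most $n$ of the sets $\UU_\ell$, and
\[
 \sum_{\ell\in\LL\setminus\BB'}\#\MM_\ell\lesssim\sum_{\ell\in\LL\setminus\BB'}\#\UU_\ell\le n\,\#\II_\star=n\,N_\star.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:instance}]
(i) Since $\Lambda\ge2$, robust factors can be absorbed into $\Lambda^\nu$. If $N_\star=0$, then $\TT_\star=\TT_0$ and the claim follows from~\eqref{eq:monotone}. Let $N_\star\ge1$. If all $j<\ell$ belong to $\LL$, then~\eqref{eq:closure}, \eqref{eq:count}, and Lemma~\ref{lem:exceptional} give
\[
 N_\ell\lesssim N_\star+\#\BB'\,(N_\star+\Lambda^d)\lesssim\Lambda^{2d+14d/\kappa}N_\star.
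\]
For sufficiently large $\nu$, this contradicts $N_\ell\ge\Lambda^\nu N_\star$. Hence, $\eta_j\le C_\star E_\star$ for some $j<\ell$, and~\eqref{eq:monotone} gives $\eta_\ell\lesssim\Lambda^6E_\star$.

(ii) Let $\ell_0\in\N_0$ be minimal with $\BB'\subseteq[0,\ell_0)$, and put $\Npre:=2\Ccls N_{\ell_0}+1$. If $N_\ell\ge\Copt N_\star+\Npre$, then $\ell>\ell_0$, and so $\ell\notin\BB$. If all $j$ with $\ell_0\le j<\ell$ belonged to $\LL$, then~\eqref{eq:closure} and~\eqref{eq:count} would give $N_\ell\le2\Ccls N_{\ell_0}+CN_\star$ with a robust $C$. This is impossible for $\Copt\ge C$. Hence, $\eta_j\le C_\star E_\star$ for some $j<\ell$, and~\eqref{eq:linear1} yields $\eta_\ell\le\Clin C_\star E_\star$.

(iii) We may assume that $\ell_0\ge1$. Then $\ell_0-1\in\BB'$, so $\TT_{\ell_0-1}$ still contains a coarse element. All elements selected in step~(iv) at earlier levels were therefore coarse, and they are pairwise distinct. Thus, $\sum_{j<\ell_0-1}\#\MM_j\lesssim\Lambda^d$. By~\eqref{eq:closure}, we conclude that $N_{\ell_0}\lesssim\#\TT_{\ell_0-1}\lesssim\Lambda^d$.
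\end{proof}

\subsection{Optimal convergence rates}
Let $\sigma_N:=\min\{E_\star:\TT_\star\in\T,\ N_\star\le N\}$. By~\eqref{eq:Eeta}, the quantity $\sup_N(N+1)^s\sigma_N$ is bounded by a robust multiple of the estimator-based approximability measure $\|u\|_{\mathbb A_s}$ of~\cite{EP19}.

\begin{corollary}\label{cor:rates}
For all $0<\theta<1$ and all $s>0$, it holds that
\begin{align*}
 \sup_{\ell\in\N_0}(N_\ell+1)^s\eta_\ell&\le2^s\Lambda^{\nu(1+s)}\sup_{N\in\N_0}(N+1)^s\sigma_N,\\
 \limsup_{\ell\to\infty}N_\ell^s\,\eta_\ell&\le\Copt^{1+s}\limsup_{N\to\infty}N^s\sigma_N.
\end{align*}
\end{corollary}

\begin{proof}
With $N:=\lfloor N_\ell/\Lambda^\nu\rfloor$, Theorem~\ref{thm:instance}(i) gives $\eta_\ell\le\Lambda^\nu\sigma_N$, and $N_\ell+1\le2\Lambda^\nu(N+1)$. If $N_\ell\to\infty$, the second bound follows from~(ii) with $N:=\lfloor(N_\ell-\Npre)/\Copt\rfloor$. Otherwise, $\MM_\ell=\emptyset$ and hence $\eta_\ell=0$ for all large $\ell$.
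\end{proof}

\section{Two examples}
We return to the original scaling. In both examples, $0<\eps\le1$, $p=1$, $\Omega=(0,1)^d$, and $\al=(1,0,\dots,0)$, so that $\Lambda\simeq1/\eps$. The stabilization is any choice satisfying~\eqref{eq:S1}--\eqref{eq:S2}.

\subsection{The order of the preasymptotic term is sharp}
Let $\Gamma_D$ be the face $x_1=0$, let $\beta=\gamma=0$, and let $u=x_1^2$. Then $f=2x_1-2\eps$, and $g$ is constant on each face. For $v\in\XX_\bullet$, the residual $R(v)$ equals $2x_1$ minus a constant on each element. Hence, the oscillation vanishes, and $\|R(v)\|_T^2\gtrsim h_T^2|T|$. Jensen's inequality shows, on \emph{every} mesh, that
\[
 \eta_\bullet^2\gtrsim\eps^{-1}\sum_{T\in\TT_\bullet}|T|^{1+4/d}\ge\eps^{-1}(\#\TT_\bullet)^{-4/d}.
\]
On the other hand, nodal interpolation gives $E_\star\lesssim\eps^{1/2}(\#\TT_\star)^{-1/d}$ on quasi-uniform meshes.

Suppose that Theorem~\ref{thm:instance}(ii) holds with some $\Npre\ge1$ and a robust $\Copt$. Choose a quasi-uniform mesh with $\#\TT_\star\simeq\Npre$. Since $\eta_\ell>0$ for all $\ell$, there is a first index with $N_\ell\ge\Copt N_\star+\Npre$, and~\eqref{eq:closure} gives $\#\TT_\ell\lesssim\Npre$ for it. Therefore,
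\[
 \eps^{-1/2}\Npre^{-2/d}\lesssim\eta_\ell\lesssim E_\star\lesssim\eps^{1/2}\Npre^{-1/d},\qquad\text{i.e.,}\qquad\Npre\gtrsim\eps^{-d}\simeq\Lambda^d.
\]
Thus, the order in Theorem~\ref{thm:instance}(iii) cannot be improved. This concerns the bound for $\eta_\ell$; we make no such claim for the energy error alone.

\subsection{Exceptional steps do occur}
Let $d=2$, $\Gamma_D=\partial\Omega$, and $\beta=\gamma=f=1$. For $v\in\XX_\bullet$, we have $\int_\Omega(\partial_1v+v)e^{x_1}\,dx=0$ and hence $\int_\Omega R(v)e^{x_1}\,dx=e-1$. The Cauchy--Schwarz inequality gives
\[
 1\lesssim\eta_\bullet^2\sum_{T\in\TT_\bullet}|T|\,\hslash_T^{-2}\le\eta_\bullet^2\,(1+\eps\,\#\TT_\bullet).
\]
By~\eqref{eq:closure}, it follows that $\eta_\ell\gtrsim1$ for all $\ell\le c\,|\log\eps|$, with a robust $c>0$. However, \eqref{eq:S2} and inverse estimates on $\TT_0$ give $\eta_0\lesssim1$. Consequently, no bound $\eta_k\le Cq^k\eta_0$ holds with $C$ and $q<1$ independent of $\eps$, and the set $\BB$ cannot be omitted from Theorem~\ref{thm:linear}.

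\section{Conclusions}
Adaptive SUPG with D\"orfler marking is instance optimal for every bulk parameter below one, without a fine initial mesh, additional marking, or coarsening. After a preasymptotic phase, the optimality constant is independent of the P\'eclet number. For the balanced algorithm, we determined the order of this phase. For the standard algorithm, Lemma~\ref{lem:exceptional} bounds the number of exceptional steps but not their position, so our $\Npre$ may depend on $f$ and $g$. Whether it can be bounded in terms of $\Lambda$ alone remains open. We have not tried to minimize the exponent $\nu$.

\begin{thebibliography}{CKNS08}

\bibitem[BD04]{BD04}
P.~Binev and R.~DeVore, Fast computation in adaptive tree approximation, \emph{Numer. Math.} 97 (2004), 193--217.

\bibitem[BDD04]{BDD04}
P.~Binev, W.~Dahmen, and R.~DeVore, Adaptive finite element methods with convergence rates, \emph{Numer. Math.} 97 (2004), 219--268.

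\bibitem[BH82]{BH82}
A.~N. Brooks and T.~J.~R. Hughes, Streamline upwind/Petrov--Galerkin formulations for convection dominated flows with particular emphasis on the incompressible Navier--Stokes equations, \emph{Comput. Methods Appl. Mech. Engrg.} 32 (1982), 199--259.

\bibitem[BHP17]{BHP17}
A.~Bespalov, A.~Haberl, and D.~Praetorius, Adaptive FEM with coarse initial mesh guarantees optimal convergence rates for compactly perturbed elliptic problems, \emph{Comput. Methods Appl. Mech. Engrg.} 317 (2017), 318--340.

\bibitem[CDD01]{CDD01}
A.~Cohen, W.~Dahmen, and R.~DeVore, Adaptive wavelet methods for elliptic operator equations: convergence rates, \emph{Math. Comp.} 70 (2001), 27--75.

\bibitem[CFPP14]{CFPP14}
C.~Carstensen, M.~Feischl, M.~Page, and D.~Praetorius, Axioms of adaptivity, \emph{Comput. Math. Appl.} 67 (2014), 1195--1253.

\bibitem[CKNS08]{CKNS08}
J.~M. Casc\'on, C.~Kreuzer, R.~H. Nochetto, and K.~G. Siebert, Quasi-optimal convergence rate for an adaptive finite element method, \emph{SIAM J. Numer. Anal.} 46 (2008), 2524--2550.

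\bibitem[DK21]{DK21}
L.~Diening and C.~Kreuzer, On the threshold condition for D\"orfler marking, \emph{Comput. Methods Appl. Math.} 21 (2021); arXiv:2003.10940.

\bibitem[DKS16]{DKS16}
L.~Diening, C.~Kreuzer, and R.~Stevenson, Instance optimality of the adaptive maximum strategy, \emph{Found. Comput. Math.} 16 (2016), 33--68.

\bibitem[D\"or96]{Dor96}
W.~D\"orfler, A convergent adaptive algorithm for Poisson's equation, \emph{SIAM J. Numer. Anal.} 33 (1996), 1106--1124.

\bibitem[DS26]{DS26}
L.~Diening and J.~Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719 (2026).

\bibitem[EP19]{EP19}
C.~Erath and D.~Praetorius, Optimal adaptivity for the SUPG finite element method, \emph{Comput. Methods Appl. Mech. Engrg.} 353 (2019), 308--327; arXiv:1806.11000.

\bibitem[Fei22]{Fei22}
M.~Feischl, Inf-sup stability implies quasi-orthogonality, \emph{Math. Comp.} 91 (2022), 2059--2094.

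\bibitem[FFP14]{FFP14}
M.~Feischl, T.~F\"uhrer, and D.~Praetorius, Adaptive FEM with optimal convergence rates for a certain class of nonsymmetric and possibly nonlinear problems, \emph{SIAM J. Numer. Anal.} 52 (2014), 601--625.

\bibitem[IP21]{IP21}
M.~Innerberger and D.~Praetorius, Instance-optimal goal-oriented adaptivity, \emph{Comput. Methods Appl. Math.} 21 (2021); arXiv:1907.13035.

\bibitem[KS16]{KS16}
C.~Kreuzer and M.~Schedensack, Instance optimal Crouzeix--Raviart adaptive finite element methods for the Poisson and Stokes problems, \emph{IMA J. Numer. Anal.} 36 (2016); arXiv:1404.3065.

\bibitem[Li26]{Li26}
Y.~Li, Rate optimality of AFEM with maximum marking, arXiv:2611.03387 (2026).

\bibitem[Ste07]{Ste07}
R.~Stevenson, Optimality of a standard adaptive finite element method, \emph{Found. Comput. Math.} 7 (2007), 245--269.

\bibitem[Ste08]{Ste08}
R.~Stevenson, The completion of locally refined simplicial partitions created by bisection, \emph{Math. Comp.} 77 (2008), 227--241.

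\bibitem[TV15]{TV15}
L.~Tobiska and R.~Verf\"urth, Robust a posteriori error estimates for stabilized finite element methods, \emph{IMA J. Numer. Anal.} 35 (2015), 1652--1671.

\bibitem[Vee16]{Vee16}
A.~Veeser, Approximating gradients with continuous piecewise polynomial functions, \emph{Found. Comput. Math.} 16 (2016), 723--750.

\bibitem[Ver05]{Ver05}
R.~Verf\"urth, Robust a posteriori error estimates for stationary convection-diffusion equations, \emph{SIAM J. Numer. Anal.} 43 (2005), 1766--1782.

\bibitem[Ver13]{Ver13}
R.~Verf\"urth, \emph{A Posteriori Error Estimation Techniques for Finite Element Methods}, Oxford University Press, 2013.

\end{thebibliography}

\end{document}
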